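# Classifying orders birational to a general quantum projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Artin's programme asks for the noncommutative projective varieties in a given birational class. We carry it out, up to equivalence of orders, for a general quantum $\mathbb P^n$ in every dimension $n\ge 3$.

Let $A$ be a connected graded noetherian domain of Gelfand–Kirillov dimension $n+1$ with the same function skewfield as such a space. We prove that $A$ is an equivalent order to the quantum toric ring of a rational polytope. No homological hypothesis is made, and $A$ need not be generated in degree one or lie in a prescribed algebra. The same conclusion holds for surfaces whose graded quotient ring is that of a general quantum polynomial ring in three variables.

## 1. Introduction

Noncommutative projective curves were classified by Artin and Stafford [AS]. For surfaces, Artin [Ar] proposed a programme in two steps: list the function skewfields, and then describe the graded domains belonging to each of them. The second step is difficult even when one good model is known. For the Sklyanin algebra $S$, Rogalski, Sierra and Stafford [RSS1] described the orders contained in $S^{(3)}$ in terms of blowups of the Sklyanin plane. An arbitrary algebra in a birational class, however, does not come with an embedding into a known one.

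This paper solves the second problem for whole birational classes in arbitrary dimension. The classes are those of the quantum polynomial rings
$$\Bbbk\langle z_0,\dots,z_n\rangle/(z_iz_j-p_{ij}z_jz_i : i<j)$$
with general parameters. For $n\geq3$, everything in such a class turns out to be toric, up to equivalence of orders.

### The main results

Fix an algebraically closed field $\Bbbk$ of any characteristic and put $M=\mathbb Z^n$. Let $T$ be the *quantum torus* generated by $x_1^{\pm1},\dots,x_n^{\pm1}$ with relations $x_ix_j=q_{ij}x_jx_i$, and let $D$ be its quotient division ring. The monomials $x^a$, for $a\in M$, satisfy $x^ax^b=q(a,b)x^bx^a$ for a bicharacter $q$.

We call $T$ *anisotropic* if $q(a,b)=1$ only when $a$ and $b$ are linearly dependent. This holds if the $q_{ij}$ with $i<j$ are multiplicatively independent. The function skewfield of a quantum polynomial ring with independent $p_{ij}$ is the quotient ring of an anisotropic torus.

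An automorphism $\varphi$ of $D$ is *monomial* if $\varphi(x^a)\in\Bbbk^\times x^{\sigma a}$ for some $\sigma\in GL(M)$, its *linear part*. It is *diagonal* if $\sigma=1$. Suppose that $\sigma$ has finite order, and let $P\subset M_{\mathbb R}$ be an $n$-dimensional rational polytope with $\sigma P=P$. The associated *quantum toric ring* is
$$B(P,\varphi)=\bigoplus_{m\ge0}\ \bigoplus_{a\in mP\cap M}\Bbbk\,x^at^m\ \subset\ D[t^{\pm1};\varphi].$$
It is a connected graded (*cg*) noetherian domain of GK-dimension $n+1$, with function skewfield $D_{gr}(B(P,\varphi))=D$.

Recall that domains $A$ and $B$ with the same quotient ring are *equivalent orders* if $cAc'\subseteq B$ and $dBd'\subseteq A$ for some nonzero $c,c',d,d'$. We normalise gradings so that $A_m\neq0$ for $m\gg0$.

**Theorem 1.1.** *Let $T$ be anisotropic of rank $n\ge3$. Let $A$ be a cg noetherian domain with $\operatorname{GKdim}A=n+1$ and $D_{gr}(A)=D$.*

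1. *For a suitable choice of $t$, the graded quotient ring is $Q_{gr}(A)=D[t^{\pm1};\varphi]$, where $\varphi$ is monomial and its linear part $\sigma$ has finite order.*
2. *For such a $t$, there is a unique $\sigma$-invariant rational polytope $P$ of dimension $n$ such that $A$ and $B=B(P,\varphi)$ are equivalent orders.*
3. *There is a nonzero graded $(A,B)$-bimodule $K\subset Q_{gr}(A)$ that is finitely generated on both sides.*

**Corollary 1.2.** *In the situation of Theorem 1.1:*

1. *$\dim_\Bbbk A_m=\operatorname{vol}(P)\,m^n+O(m^{n-1})$.*
2. *If $A$ is a maximal order, then $A=\operatorname{End}_B(K)$ for a reflexive graded right $B$-module $K$ of rank one.*

For surfaces we obtain the same answer when the graded quotient ring is general.

**Theorem 1.3.** *Let $S$ be a quantum polynomial ring in three variables with multiplicatively independent parameters. Write $Q_{gr}(S)=D[t^{\pm1};\varphi]$, where $t=z_0$ and $x_i=z_iz_0^{-1}$. Then every cg noetherian domain $A$ with $\operatorname{GKdim}A=3$ and $Q_{gr}(A)=Q_{gr}(S)$ is an equivalent order to $B(P,\varphi)$ for a unique rational polygon $P$.*

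**Remark 1.4.** Theorem 1.3 treats only part of the birational class of the quantum plane, and its conclusion fails for other twists $\varphi$ (Example 8.1). We do not address Artin's conjectural list of function skewfields.

### History

The birationally commutative surfaces of GK-dimension 3 are classified in [RS, Si]. For the Sklyanin class, subalgebras are treated in [RSS1] and overrings in [RSS2]. Van den Bergh [VdB] constructed the blowup of a noncommutative surface at a point of a commutative curve, and Rains [Ra] developed the birational geometry of the resulting rationally ruled surfaces. We know of no earlier classification of all the models of a skewfield that has dimension at least three and is infinite over its centre.

Quantum toric varieties are due to Ingalls; see the account in [Go]. When two quantum projective spaces are birational to each other is studied in [Ri, Vi]. The structure of quantum tori was investigated by McConnell and Pettit [MP] and by Brookes [Br]. Along the way we determine the automorphisms of $D$ (Proposition 5.1). Earlier rigidity results for general quantum polynomials and for completed tori are in [Av, Ya].

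### The proofs

The first task is to relate $A$ to $T$ at all. We show that $A$ stabilises a finitely generated module over $T[t^{\pm1};\varphi]$ (Theorem 4.2).

A growth estimate supplies a chain of lattices, over a principal ideal domain, on which $A$ acts and whose length grows almost linearly. For this estimate we adapt Petridis's proof of Plünnecke's inequality [Pe], which Lecouvey [Le] transferred to division rings. Homomorphisms between modules of length about $m$ form a space of dimension at most about $m^2$, while $A_m$ has dimension about $m^n$. As $n\ge3$, this forces the chain to stop.

The elements of $A$ now have Newton polytopes, and these determine $P$. It remains to control the base locus of $A$ on the toric variety of $P$. As in [RSS1, Section 8], we move base points along a commutative curve by multiplying on the other side. Here the curves correspond to the edges of $P$. Each carries at least two independent translations, and this prevents base points from accumulating as they do in a noncommutative blowup.

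### Further results

The first half of the argument needs neither a grading nor a chain condition.

**Theorem 1.5** (Corollary 4.3). *Let $T$ be anisotropic of rank $n\geq3$. If $R\subset D$ is a finitely generated subalgebra with quotient ring $D$ and $\operatorname{GKdim}R=n$, then $cRc'\subseteq T$ for some $c,c'\in D^\times$.*

### Organisation of the paper

Section 2 collects facts on valuations and toric rings. Section 3 proves the growth estimate, and Section 4 uses it to find a stable lattice. Section 5 determines the graded quotient ring. Section 6 analyses base loci along edges, and Section 7 proves the main results. Section 8 gives examples.

## 2. Basic results

**Notation 2.1.** Throughout, $n\geq 2$ and $\varphi$ is monomial, unless stated otherwise. Put
$$\widetilde T=T[t^{\pm1};\varphi]\ \subset\ Q=D[t^{\pm1};\varphi],$$
graded by the degree in $t$. If $\varphi$ is diagonal, then $\widetilde T$ is a quantum torus of rank $n+1$.

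We write $|X|=\dim_\Bbbk X$. The product of two subspaces means the span of the products of their elements. Veronese rings are written $A^{(r)}$; they are noetherian when $A$ is [AZ, Proposition 5.10]. In an inclusion $cAc'\subseteq B$ between graded orders, we may take $c$ and $c'$ to be homogeneous, by clearing denominators and taking leading components.

**Lemma 2.2.** *Let $A$ and $B$ be graded orders in $Q$. Let $K\subset Q$ be a nonzero graded $(A,B)$-bimodule, finitely generated on both sides. Then $A$ and $B$ are equivalent orders.*

*Proof.* Choose nonzero $c,c'$ with $cK\subseteq B$ and $Kc'\subseteq A$. For $0\ne u\in K$ we have $cAu\subseteq B$ and $uBc'\subseteq A$. ∎

**Notation 2.3.** Let $w:M_{\mathbb R}\to\mathbb R$ be linear. For $0\neq u=\sum c_ax^a\in T$, put $v_w(u)=\min\{w(a):c_a\ne0\}$. Let $\operatorname{in}_w(u)$ be the sum of the terms that attain this minimum.

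Then $v_w$ extends to a valuation of $D$, and $\operatorname{in}_w$ extends multiplicatively to $D^\times$. For fixed $u\in D^\times$, the function $w\mapsto v_w(u)$ is continuous and piecewise linear, with finitely many integral linear pieces. We use initial forms in two cases.

* If $w$ is injective on $M$, then $\operatorname{in}_w(u)\in\Bbbk^\times x^{\lambda_w(u)}$ for a surjective homomorphism $\lambda_w:D^\times\to M$. Elements with distinct values of $\lambda_w$ are linearly independent.
* If the kernel of $w$ on $M$ is $\mathbb Za$, then $\operatorname{in}_w(u)\in\Bbbk(x^a)\,x^b$, where $w(b)=v_w(u)$.

For a homogeneous element $u=dt^m$ of $Q$, set $v_w(u)=v_w(d)$, $\lambda_w(u)=\lambda_w(d)$ and $\operatorname{in}_w(u)=\operatorname{in}_w(d)t^m$. These remain compatible with products when $\varphi$ is diagonal.

**Lemma 2.4.** *Let $\varphi$ be diagonal. Let $u,c,c'\in Q$ be nonzero and homogeneous, with $cu^kc'\in\widetilde T$ for all $k\ge1$. Then there is a unique lattice polytope $N(u)$ such that $v_w(u)=\min_{N(u)}w$ for all $w$.*

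*Proof.* The function $w\mapsto k\,v_w(u)+v_w(cc')$ is a minimum of linear functions, so it is concave. Dividing by $k$ and letting $k\to\infty$ shows that $w\mapsto v_w(u)$ is concave. It is therefore the minimum of its linear pieces. ∎

We call $N(u)$ the *Newton polytope* of $u$. It contains every $\lambda_w(u)$. Newton polytopes add under multiplication and are unchanged by conjugation.

Let $D_i$ be the division ring generated by the $x_j$ with $j\ne i$. Let $R_i=D_i[x_i^{\pm1}]\subset D$. This skew Laurent ring is a principal ideal domain and an Ore localisation of $T$.

**Lemma 2.5.** $\bigcap_{i=1}^nR_i=T$.

*Proof.* Order $M$ and embed $D$ in the Mal'cev–Neumann series ring of $T$. The series of an element of $R_i$ involves only finitely many powers of $x_i$. So an element of the intersection has finite support. ∎

**Notation 2.6.** If $\varphi$ is diagonal, then $B=B(P,\varphi)$ is generated by finitely many monomials, which commute up to scalars. Thus $B$ is a factor of a quantum polynomial ring. By the Hilbert basis theorem, $A\otimes_\Bbbk B^{op}$ is left noetherian whenever $A$ is. In general, $B(P,\varphi)$ is a finite module on both sides over $B^{(r)}=B(rP,\varphi^r)$, and $\varphi^r$ is diagonal for suitable $r$.

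For the rest of this section, $\varphi$ is diagonal and $P$ is a lattice polytope. For a vertex $p$, put $g_p=x^pt$. For a face $F$, let $\mathfrak p_F$ be the ideal of $B$ spanned by the monomials outside the cone over $F$.

**Lemma 2.7.** *Let $T$ be anisotropic, and let $N$ be a finitely generated graded right $B$-module. If $N/N\mathfrak p_e$ is finite dimensional for every edge $e$ of $P$, then $N$ is finite dimensional.*

*Proof.* We show by induction that $N/N\mathfrak p_F$ is finite dimensional for each face $F$ of positive dimension. This suffices, as $\mathfrak p_P=0$. Let $\dim F\geq2$, and replace $N$ by $N/N\mathfrak p_F$.

Let $F'$ be a facet of $F$ and let $\mathfrak a$ be a monomial ideal. Then $N\mathfrak a/N\mathfrak a\mathfrak p_{F'}$ is spanned by the images of $N/N\mathfrak p_{F'}$ under multiplication by the monomial generators of $\mathfrak a$. Hence $N/N\mathfrak b$ is finite dimensional for any product $\mathfrak b$ of the ideals $\mathfrak p_{F'}$.

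Choose a monomial $z$ in the relative interior of the cone over $F$. Some such $\mathfrak b$ lies in $zB+\mathfrak p_F$, so $N/Nz$ is finite dimensional. Thus the Hilbert function of $N$ is bounded.

Each graded piece of $N[z^{-1}]$ is now a finite dimensional module over the subtorus of $T$ parallel to $F$. If one were nonzero, taking determinants would give $q(a,b)^k=1$ for independent $a,b$ and some $k>0$. This contradicts anisotropy. So a power of $z$ kills $N$, and $N$ is finite dimensional. ∎

The next lemma is a form of Serre vanishing with coefficients in $A$. It is proved by the usual descending induction; compare [AZ, Section 7].

**Lemma 2.8.** *Let $A\subset Q$ be a cg noetherian subalgebra. Let $L$ be a graded right ideal of $B$ with $AL\subseteq L$, and put $K_j=A_{\ge j}L$. Then there is an integer $k_0$ with the following property. If $u\in L_m$, $j\le m-k_0$ and $(uB+K_j)/K_j$ is finite dimensional, then $u\in K_j$.*

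*Proof.* For a right $B$-module $N$, let $H^i(N)$ be the cohomology of the finite Čech complex
$$N\to\bigoplus_pN[g_p^{-1}]\to\bigoplus_{p<p'}N[g_p^{-1},g_{p'}^{-1}]\to\cdots.$$
For $N=B$, the terms are spanned by monomials and the maps are signed inclusions. So $H^i(B)$ has the same Hilbert function as the local cohomology of the commutative toric ring of $P$. In particular it vanishes in large degree.

Bigrade $A\otimes B^{op}$ by its two degrees, and let $\mathcal N$ be a finitely generated bigraded left module over it. We claim that each $H^i(\mathcal N)$ vanishes once the second degree is large. This holds for free modules, and it holds for all modules when $i\gg0$. As the ring is left noetherian, the claim follows by descending induction on $i$.

Take $\mathcal N=\bigoplus_{j\ge0}K_j$, with $(K_j)_m$ in bidegree $(j,m-j)$. If $A$ is generated in degrees at most $r$, then $K_j=\sum_{d=1}^rA_dK_{j-d}$ for $j\geq r$. So $\mathcal N$ is finitely generated. Hence there is $k_0$ with $H^1(K_j)_m=0$ whenever $m-j\ge k_0$.

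Finally, $H^0(L)=0$, so $H^0(L/K_j)$ embeds in $H^1(K_j)$. The class of $u$ lies in $H^0(L/K_j)_m$, and so it is zero. ∎

## 3. A growth estimate

**Assumption 3.1.** In this section and the next, $\varphi$ is diagonal and $A\subset Q$ is a finitely generated cg subalgebra with $Q_{gr}(A)=Q$ and $\operatorname{GKdim}A=n+1$. We fix a finite dimensional graded subspace $V\ni1$ that generates $A$, and put $\gamma(m)=|V^m|$.

Fix an injective $w$. The vectors $(\lambda_w(u),\deg u)$, for nonzero homogeneous $u\in A$, generate $\mathbb Z^{n+1}$. Choose $n+1$ elements of $A$ whose vectors are independent. The ordered monomials in them are linearly independent. Hence, for some $\epsilon>0$,
$$\epsilon m^{n+1}\le\gamma(m)\le m^{n+1+o(1)}.\tag{3.2}$$
Since $V^m$ has $O(m)$ homogeneous components, one of them has dimension at least a positive constant times $m^n$.

The following is the argument of [Pe, Proposition 2.1] in the linear form of [Le], with multiplication allowed on both sides.

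**Lemma 3.3.** *Let $Y\subset\widetilde T$ be spanned by finitely many monomials, and let $X\subset Q$ be a finite dimensional graded subspace. Suppose that $|XY|=\kappa|X|$, and that $|X'Y|\ge\kappa|X'|$ for every graded $X'\subseteq X$. Then*
$$|UXWY|\le\kappa\,|UXW|$$
*whenever $U\subset Q$ is finite dimensional and graded, and $W$ is spanned by finitely many monomials.*

*Proof.* The space $UXW$ is a finite sum of spaces $\theta(X)$, where $\theta(u)=cub$ for a nonzero homogeneous $c$ and a monomial $b$. Since $bY=Yb$, we have $\theta(X')Y=\theta(X'Y)$. We use induction on the number of summands.

Suppose that $|SY|\le\kappa|S|$ for a graded space $S$, and put $X'=X\cap\theta^{-1}(S)$. Then $\theta(X')Y\subseteq SY\cap\theta(X)Y$, so
$$|(S+\theta(X))Y|\le|SY|+|XY|-|X'Y|\le\kappa\bigl(|S|+|X|-|X'|\bigr)=\kappa\,|S+\theta(X)|.\qquad∎$$

Let $W_m$ be the span of the monomials $x^at^i$ all of whose $n+1$ exponents lie between $0$ and $m$. The product $V^mW_m$ may be much larger than either factor. The next result corrects this by inserting one element between them.

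**Proposition 3.4.** *For each $m$ there is a nonzero homogeneous $u\in A$, depending on $m$, such that $|V^muW_m|\le m^{n+1+o(1)}$.*

*Proof.* Choose $k$ so that each $z\in\{x_1,\dots,x_n,t\}$ equals $cd^{-1}$ with $c,d\in V^k$. The sum of $\gamma(l+k)-\gamma(l)$ over $m\le l\le2m$ is at most $k\gamma(2m+k)$. So for some $l$ in this range,
$$\gamma(l+k)-\gamma(l)\le k\gamma(2m+k)/m.$$

For $z$ as above, put $S_j=V^l+V^lz+\dots+V^lz^j$. Then $S_1d\subseteq V^{l+k}$. Also, right multiplication by $z$ maps $S_j/S_{j-1}$ onto $S_{j+1}/S_j$. Hence $|S_m|\le\gamma(l)+k\gamma(2m+k)$.

Let $Y$ be the span of all the $z^j$ with $0\le j\le m$, for all $n+1$ choices of $z$. By (3.2), $|V^lY|\le m^{o(1)}|V^l|$. Choose a nonzero graded $X\subseteq V^l$ that minimises $\kappa=|XY|/|X|$. Then $\kappa\le m^{o(1)}$. Applying Lemma 3.3 with $W=\Bbbk,Y,\dots,Y^n$ in turn gives
$$|V^mXY^{n+1}|\le\kappa^{n+1}|V^mX|\le\kappa^{n+1}\gamma(3m).$$
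Since $W_m\subseteq Y^{n+1}$, any nonzero homogeneous $u\in X$ will do. ∎

## 4. A stable lattice

In this section and the next, $T$ is anisotropic and $n\ge3$. We use two known results.

* The Krull dimension of a quantum torus is the largest rank of a subgroup of $M$ whose monomials commute [Br]. So $T$ has Krull dimension one, and $T/I$ has finite length for every nonzero right ideal $I$.
* Every simple $T$-module has endomorphism ring $\Bbbk$. This is the Nullstellensatz for constructible algebras [MR, Theorem 9.4.21].

**Lemma 4.1.** *If $N$ and $N'$ are right $R_i$-modules of dimension at most $\Lambda$ over $D_i$, then $|\operatorname{Hom}_{R_i}(N,N')|\le\Lambda^2$.*

*Proof.* Both modules have length at most $\Lambda$. So it suffices to show that a simple $R_i$-module $S$ has only scalar endomorphisms.

As $S$ is a torsion $T$-module, it has a simple $T$-submodule $S_0$. Then $S=S_0R_i$. Since $R_i$ is an Ore localisation of $T$, every nonzero $T$-submodule of $S$ meets $S_0$. Thus $S_0$ is the socle of $S$ over $T$. An endomorphism of $S$ therefore preserves $S_0$ and acts on it by a scalar. It acts by the same scalar on $S$. ∎

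**Theorem 4.2.** *Under Assumption 3.1, there are $c,c'\in D^\times$ with $cAc'\subseteq\widetilde T$.*

*Proof.* Fix $i$, and write $z=x_i$, $\widetilde R_i=R_i[t^{\pm1};\varphi]$ and $\Delta=D_i[t^{\pm1};\varphi]$. Ranks will be taken on the right over the graded division ring $\Delta$. By a *lattice* we mean a nonzero finitely generated graded right $\widetilde R_i$-submodule of $Q$. Every lattice has the form $d\widetilde R_i$ with $d\in D^\times$.

Let $w$ be the $i$th coordinate function, and put $\delta(u)=-v_w(u)-v_{-w}(u)$ for nonzero homogeneous $u$. Then $\delta$ is additive on products. For $0\neq d\in R_i$ we have $\delta(d)=\dim_{D_i}R_i/dR_i$. Setting $\delta(d\widetilde R_i)=\delta(d)$, we obtain
$$\delta(uL)=\delta(u)+\delta(L),\qquad\operatorname{rank}(L'/L)=\delta(L)-\delta(L')$$
for lattices $L\subseteq L'$. As $v_w$ and $v_{-w}$ are valuations, there is a constant $C>0$ with $\delta(u)\le Cs$ for all nonzero homogeneous $u\in V^s$.

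We claim that some lattice $L$ satisfies $AL\subseteq L$. Suppose not. Take $m$ large and $u$ as in Proposition 3.4. Then the lattices $L_j=V^ju\widetilde R_i$ increase strictly with $j$.

**Step 1: a long part of this chain has small total rank.**

Let $Z_k$ be the span of $1,z,\dots,z^k$, and put $E_j=V^juZ_m\Delta$. Choose a homogeneous $\Delta$-basis of $E_m$ inside $V^muZ_m$. Multiplying it by the $(m+1)^n$ monomials of $W_m$ that do not involve $z$ gives linearly independent elements of $V^muW_m$. Hence
$$\Lambda:=\operatorname{rank}E_m\le m^{1+o(1)}.$$

For $0\le j<m$, put $e_j=\operatorname{rank}(E_{j+1}/E_j)$. Then $\sum e_j\le\Lambda$.

Suppose that $e_j<m$. Let $F_k$ be the image of $V^{j+1}uZ_k\Delta$ in $L_{j+1}/L_j$. Then $F_{k+1}=F_k+F_kz$ and $\operatorname{rank}F_m\le e_j$. So $F_k=F_{k+1}$ for some $k<m$. Since $z$ normalises $\Delta$, comparing ranks gives $F_kz=F_k$. Thus $F_k$ is an $\widetilde R_i$-submodule. It contains the generators, so it is all of $L_{j+1}/L_j$. We conclude that $\operatorname{rank}(L_{j+1}/L_j)\le e_j$.

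At most $\Lambda/m\leq m^{o(1)}$ indices have $e_j\ge m$. So there are $j$ and $J\geq m^{1-o(1)}$ with
$$\operatorname{rank}(L_{j+2J}/L_j)\le\Lambda.$$

**Step 2: counting homomorphisms.**

Put $s=\lfloor J/(C+2)\rfloor$. Left multiplication by a homogeneous element of $V^s$ induces a homomorphism of right $\widetilde R_i$-modules
$$L_{j+J}/L_j\longrightarrow L_{j+J+s}/L_{j+s}.$$
It is determined by its restriction to degree zero. By Lemma 4.1, the homomorphisms of any given degree form a space of dimension at most $\Lambda^2\le m^{2+o(1)}$.

By (3.2), some homogeneous component of $V^s$ has dimension at least $m^{n-o(1)}$. Since $n\ge3$ and $m$ is large, some nonzero homogeneous $u'\in V^s$ induces the zero map. That is, $u'L_{j+J}\subseteq L_{j+s}$. Therefore
$$\delta(u')\ge\delta(L_{j+s})-\delta(L_{j+J})\ge J-s>Cs.$$
This contradicts the choice of $C$ and proves the claim.

Thus for each $i$ we have an $A$-stable lattice $d_i\widetilde R_i$. By the Ore conditions there are nonzero $c,c'\in D$ with $c'\in d_iT$ and $cd_i\in T$ for every $i$. Then $cAc'\subseteq\widetilde R_i$ for every $i$. Lemma 2.5 completes the proof. ∎

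**Corollary 4.3.** *Let $R\subset D$ be a finitely generated subalgebra with quotient ring $D$ and $\operatorname{GKdim}R=n$. Then $cRc'\subseteq T$ for some $c,c'\in D^\times$.*

*Proof.* Let $W\ni1$ be a finite dimensional generating space for $R$. Apply Theorem 4.2, with $\varphi=1$, to the Rees ring $\bigoplus W^mt^m$. ∎

## 5. The graded quotient ring

A graded domain with function skewfield $D$ has graded quotient ring $D[t^{\pm1};\psi]$ for some automorphism $\psi$. We now reduce to the diagonal automorphisms treated above.

**Proposition 5.1.** *For every $\Bbbk$-automorphism $\psi$ of $D$ there is $u\in D^\times$ such that $d\mapsto u^{-1}\psi(d)u$ is monomial.*

*Proof.* By Corollary 4.3, $c\,\psi(T)\,c'\subseteq T$ for some $c,c'$. By Lemma 2.4, both $\psi(x^a)$ and its inverse have Newton polytopes. Their sum is $\{0\}$, so $N(\psi(x^a))$ is a single point $\sigma a$. The map $\sigma:M\to M$ is additive.

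Take initial forms for an injective $w$. This gives $q(\sigma a,\sigma b)=q(a,b)$, so $\sigma$ is injective by anisotropy. It follows that $\lambda_w$ maps $\psi(T)\smallsetminus\{0\}$ into $\sigma M$. The same is then true of $\psi(D)^\times=D^\times$. Hence $\sigma$ is bijective.

Let $L=\psi(T)c'T\subseteq c^{-1}T$. The operators
$$\theta_a(u)=\psi(x^a)\,u\,(x^{\sigma a})^{-1}$$
preserve $L$ and every valuation $v_w$. They commute with each other, because $\sigma$ preserves $q$. They therefore act on the nonzero space
$$\{u\in L: v_w(u)\ge v_w(c')\text{ for all }w\}.$$
This space is finite dimensional, since for $u$ in it the element $cu\in T$ is supported in $N(cc')$. A common eigenvector $u$ of the $\theta_a$ has the required property. ∎

**Lemma 5.2.** *Let $\varphi$ be monomial. If $Q=Q_{gr}(A)$ for a cg domain $A$ of finite GK-dimension, then the linear part $\sigma$ of $\varphi$ has finite order.*

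*Proof.* Suppose that $\sigma$ has a complex eigenvalue $\zeta$ with $|\zeta|>1$. Choose an additive map $\ell:M\to\mathbb C$ with $\ell\sigma=\zeta\ell$, and $b\in M$ with $\ell(b)\ne0$. Write $x^b=u^{-1}u'$ with $u,u'\in A_r$. Multiplying both on the left, we may assume that $|\zeta|^r\ge2$.

Consider the $2^k$ products of $k$ factors, each equal to $u$ or $u'=ux^b$. Up to a common translation, their values under $\lambda_w$ are the sums $\sum_{i=1}^k\varepsilon_i\sigma^{ri}b$ with $\varepsilon_i\in\{0,1\}$. Applying $\ell$ shows that these are distinct. So $A$ has exponential growth, a contradiction.

By Kronecker's theorem, some power $\tau$ of $\sigma$ is therefore unipotent. If $\tau b=b$, then
$$q(\tau a-a,\,b)=q(\tau a,\tau b)\,q(a,b)^{-1}=1$$
for all $a$. If $\tau\ne1$, then the image and kernel of $\tau-1$ are both nonzero, and anisotropy forces both to have rank one. Their ranks add up to $n\geq3$, which is impossible. So $\tau=1$. ∎

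## 6. Base loci along edges

**Assumption 6.1.** In this section $T$ is anisotropic and $\varphi$ is diagonal. If $n=2$, we also assume that $\widetilde T$ is anisotropic. We fix a cg noetherian subalgebra $A$ with $Q_{gr}(A)=Q$, and an $n$-dimensional lattice polytope $P$. Put $B=B(P,\varphi)$. We assume:

(a) there is a nonzero graded right ideal $L$ of $B$ with $AL\subseteq L$;

(b) $N(u)\subseteq mP$ for all nonzero $u\in A_m$;

(c) each vertex $p$ of $P$ lies in $N(u_p)$ for some $u_p\in A_1$.

The polytopes in (b) and (c) exist by (a) and Lemma 2.4. As before, put $K_j=A_{\ge j}L$. The modules $L/K_j$ record the base locus of $A$ in degrees at least $j$.

**Notation 6.2.** Fix an edge $e$ and an endpoint $p$ of it. Let $a\in M$ be the primitive vector along $e$ from $p$. Put $y=x^a$ and $g=g_p$, and define $\alpha\in\Bbbk^\times$ by $gy=\alpha yg$. Set
$$B'=B[g^{-1}],\qquad\mathfrak p=\mathfrak p_eB',\qquad L'=LB',\qquad K'_j=K_jB'.$$
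Thus $B'$ is spanned by the $x^bg^m$ with $m\in\mathbb Z$ and $b$ in the cone generated by $P-p$. Also $(B'/\mathfrak p)_0=\Bbbk[y]$.

The Rees ring of $\mathfrak p$ is generated by finitely many elements that commute up to scalars, so it is noetherian. Hence the Artin–Rees lemma holds: for finitely generated right $B'$-modules $N'\subseteq N$,
$$N'\cap N\mathfrak p^d\subseteq N'\mathfrak p\quad\text{for }d\gg0.\tag{6.3}$$

Choose $w$ whose minimum on $P$ is attained exactly on $e$, and whose kernel on $M$ is $\mathbb Za$. For homogeneous $u$, put
$$\nu(u)=v_w(u)-w(p)\deg u.$$
Then $\nu\ge0$ on $A$ and on $B'$, and $\mathfrak p$ is spanned by the homogeneous elements of $B'$ with $\nu>0$. On $B'$, the function $\nu$ takes only finitely many values below any bound. Each $\mathfrak p^d$ contains all homogeneous elements of $B'$ for which $\nu$ is large enough. By anisotropy, $b\mapsto q(b,a)$ is injective on $M/\mathbb Za$.

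The next result says that the base locus on the edge is bounded independently of $j$.

**Proposition 6.4.** *There is $\pi\in\Bbbk[y]$ with $\pi(0)\ne0$ such that $L'_0\,\pi\subseteq K'_j+L'\mathfrak p$ for all $j$.*

*Proof.* By (6.3), elements of $L'_0$ with large $\nu$ lie in $L'\mathfrak p$. So it suffices to treat one value $\eta$ of $\nu$ on $L'_0$ at a time. For this value we need a polynomial, nonzero at $0$ and independent of $j$, which multiplies each element of value $\eta$ into $K'_j$ modulo elements of $L'_0$ of larger value. The product of finitely many such polynomials will serve as $\pi$.

The initial forms of the elements of $L'_0$ of value $\eta$, together with $0$, form a free right $\Bbbk[y]$-module of rank one. Let $\ell=\operatorname{in}_w(u_0)$ generate it. For homogeneous $u\in A$, write
$$\bar u=\ell^{-1}\operatorname{in}_w(u)\,\ell .$$

Let $E_m\subset\Bbbk(y)$ consist of $0$ and those $f$ with $fg^m=\bar u$ for some $u\in A_m$ with $\nu(u)=0$. For such a $u$, the element $uu_0g^{-m}\in(K'_m)_0$ has initial form $\ell f$. Thus $E_m\subseteq\Bbbk[y]$.

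Let $\pi_j$ be the greatest common divisor of $\bigcup_{m\ge j}E_m$. Every nonzero element of $\ell\pi_j\Bbbk[y]$ is the initial form of an element of $(K'_j)_0$. So it remains to show that the $\pi_j$ all divide one polynomial that is nonzero at $0$.

Write $\bar u_p=h(y)g$. Perturb $w$ slightly so that $w(a)>0$. Its minimum on $N(u_p)$ is then attained at $p$. This shows that $\operatorname{in}_w(u_p)g^{-1}$ has order zero at $y=0$. Conjugation by $\ell$ does not alter that order, so $h(0)\ne0$. The element $u_p^m$ gives
$$h_m(y)=h(y)h(\alpha y)\cdots h(\alpha^{m-1}y)\in E_m.$$
Hence the roots of every $\pi_j$ lie in $Z\subset\Bbbk^\times$, the union of the $\langle\alpha\rangle$-orbits of the roots of $h$.

We next move $Z$ off itself. For homogeneous $u\in A$ with $\nu(u)=w(b)$, put $\beta(u)=q(b,a)$. The function $\beta$ is multiplicative. Its values generate $q(M,a)$, because $Q_{gr}(A)=Q$.

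The group $q(M,a)$ contains an element of infinite order modulo $\langle\alpha\rangle$. For $n\ge3$ this is because it has rank $n-1\ge2$. For $n=2$ it follows from the anisotropy of $\widetilde T$. As $Z$ is a finite union of $\langle\alpha\rangle$-orbits, by passing to a power we find $u\in A_k$ such that $\beta=\beta(u)$ satisfies
$$\beta Z\cap Z=\varnothing.$$
Write $\bar u=f(y)x^bg^k$.

The homogeneous elements of $A$ with $\nu\ge\nu(u)$ span an ideal. Choose finitely many homogeneous generators for it as a left ideal. Let $s_1,\dots,s_r$ be those with $\nu(s_l)=\nu(u)$, and write $\bar s_l=f_l(y)x^bg^{k_l}$. Express $uu_p^m$ in terms of the generators and take initial forms. With $m_l=m+k-k_l$, this gives
$$f(y)\,h_m(\beta\alpha^ky)\ \in\ \sum_{l=1}^rE_{m_l}\,f_l(\alpha^{m_l}y).$$

Let $\xi\in Z$. Then $\beta\alpha^k\xi\notin Z$, so $h_m(\beta\alpha^k\xi)\neq0$. Hence, for each $j$ and all large $m$,
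$$\operatorname{ord}_\xi f\ \ge\ \operatorname{ord}_\xi\pi_j+\min_l\ \operatorname{ord}_{\alpha^{m_l}\xi}f_l.$$
If $\alpha$ has infinite order, the last term is zero for $m\gg0$. So $\operatorname{ord}_\xi\pi_j\le\operatorname{ord}_\xi f$ for all $\xi\in Z$. If $\alpha$ has finite order, then $Z$ is finite and the last term is bounded. In both cases the $\pi_j$ divide a fixed polynomial with roots in $Z$. ∎

The space $(L'/L'\mathfrak p)_0$ is a finitely generated $\Bbbk[y]$-module. So the proposition gives an integer $\rho$ such that
$$\bigl|\bigl(L'/(K'_j+L'\mathfrak p)\bigr)_0\bigr|\le\rho\quad\text{for all }j,$$
and $y$ acts invertibly on this space. Multiplying by powers of $g$, we see that the same holds in every degree.

**Lemma 6.5.** *Let $X=L'/(K'_j+L'\mathfrak p^d)$, where $d\geq1$. For each $m$, the endomorphisms of degree $m$ of the right $B'$-module $X$ form a space of dimension at most $\rho^2$.*

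*Proof.* We first show that each generalised eigenspace of $y$ on $X_m$ has dimension at most $\rho$.

Filter $X_m$ by its products with the ideals $\{\nu\ge\eta\}$ of $B'_0$. This filtration is finite. The factor at $\eta=w(b)$ is the image of $(X/X\mathfrak p)_m$ under right multiplication by $x^b$, for a suitable representative $b$ modulo $\mathbb Za$. This multiplication scales the eigenvalues of $y$ by $q(b,a)$.

Distinct values of $\eta$ give distinct scalars $q(b,a)$, and the eigenvalues on $(X/X\mathfrak p)_m$ are nonzero. So each generalised eigenspace of $(X/X\mathfrak p)_m$ contributes to a given eigenvalue on $X_m$ at most once. This proves the bound.

Since $\mathfrak p$ acts nilpotently, $X$ is generated by at most $\rho$ generalised eigenvectors in $X_0$. An endomorphism of degree $m$ sends each of them into the generalised eigenspace of $X_m$ with the same eigenvalue. The lemma follows. ∎

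**Theorem 6.6.** *Under Assumption 6.1, $L$ contains a nonzero graded $(A,B)$-bimodule that is finitely generated on both sides.*

*Proof.* The space $A_m$ acts by left multiplication on each module $X$ of Lemma 6.5. The kernel of this action has codimension at most $\rho^2$. These kernels decrease as $j$ and $d$ increase, so their intersection also has codimension at most $\rho^2$.

There are finitely many pairs $(e,p)$, and $|A_m|$ is unbounded. So there is a nonzero homogeneous $u\in A$ that kills $X$ for every $j$ and $d$ and for every pair $(e,p)$.

Fix $j$, and let $N=(uL+K_j)/K_j$. For each pair $(e,p)$, the submodule $N[g^{-1}]$ of $L'/K'_j$ lies in $(L'/K'_j)\mathfrak p^d$ for all $d$. By (6.3), $N[g^{-1}]=N[g^{-1}]\mathfrak p$. Thus $N/N\mathfrak p_e$ is killed by a power of $g_p$ for both endpoints $p$ of $e$, and so it is finite dimensional. By Lemma 2.7, $N$ is finite dimensional.

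This holds for every $j$. So Lemma 2.8 gives
$$(uL)_m\subseteq(K_{m-k_0})_m\subseteq A\,L_{\le k_0}\quad\text{for all }m.$$
The bimodule $K=AuL$ therefore lies in the noetherian left $A$-module $AL_{\le k_0}$. It also lies in the noetherian right $B$-module $L$. ∎

## 7. The structure of noetherian orders

We first arrange Assumption 6.1 by passing to a Veronese ring, and then remove the Veronese ring again.

**Proposition 7.1.** *Let $T$ and $\varphi$ be as in Assumption 6.1. Let $A$ be a cg noetherian algebra with $Q_{gr}(A)=Q$, and suppose that $cAc'\subseteq\widetilde T$ for some $c,c'\in D^\times$. Then there are an $n$-dimensional rational polytope $P$ and an integer $r\ge1$ such that:*

1. *$N(u)\subseteq mP$ for all nonzero $u\in A_m$, and every vertex of $rP$ lies in $N(u)$ for some $u\in A_r$;*
2. *$Q^{(r)}$ contains a nonzero graded $(A^{(r)},B(P,\varphi)^{(r)})$-bimodule that is finitely generated on both sides.*

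*Proof.* Let $A$ be generated by homogeneous elements $u_1,\dots,u_k$ of positive degrees $d_i$. By Lemma 2.4 we may define $P$ to be the convex hull of the polytopes $d_i^{-1}N(u_i)$. Since the $v_w$ are valuations, $N(u)\subseteq mP$ for all nonzero $u\in A_m$. The vectors $(\lambda_w(u),\deg u)$ lie in the cone over $P$ and generate $\mathbb Z^{n+1}$, so $\dim P=n$.

Let $r$ be a common multiple of the $d_i$. Then $rP$ is a lattice polytope, and each of its vertices lies in some $N(u_i^{r/d_i})$. This proves (1).

For (2), replace $A,P,\varphi,t$ by $A^{(r)},rP,\varphi^r,t^r$, and put $B=B(P,\varphi)$. An element of degree $m$ in $cAc'B$ lies in $\widetilde T$, and its Newton polytope lies in $N(cc')+mP$. Choose $b\in M$ and $l\ge0$ with $b+N(cc')\subseteq lP$, and put $z=x^bt^lc$. Then $L=zAc'B$ is a right ideal of $B$, and it is stable under $zAz^{-1}$.

Thus $zAz^{-1}$ satisfies Assumption 6.1. If $K$ is the bimodule given by Theorem 6.6, then $z^{-1}K$ satisfies (2). ∎

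**Lemma 7.2.** *Let $A$ be a cg subalgebra with $Q_{gr}(A)=Q$, and let $B=B(P,\varphi)$.*

1. *If $Q^{(r)}$ contains a nonzero graded $(A^{(r)},B^{(r)})$-bimodule $K^0$ that is finitely generated on both sides, then so is the $(A,B)$-bimodule $K=AK^0B$.*
2. *If $B(P,\varphi)$ and $B(P',\varphi)$ are equivalent orders, then $P=P'$.*

*Proof.* (1) Write $B=\sum B^{(r)}b_i$, a finite sum. Then $K=\sum AK^0b_i$ is finitely generated on the left. Choose nonzero homogeneous $c_0,\dots,c_{r-1}\in A$ whose degrees represent all the classes modulo $r$. Then $A\subseteq\sum c_i^{-1}A^{(r)}$. So $K$ lies in $\sum c_i^{-1}K^0B$, which is a noetherian right $B$-module.

(2) Suppose that $cB(P,\varphi)c'\subseteq B(P',\varphi)$ with $c,c'$ homogeneous. Let $u=x^at^m$, where $m>0$, $\sigma^m=1$ and $a\in mP$. Then
$$v_w(cu^kc')=k\,w(\sigma^{\deg c}a)+O(1)$$
as $k\to\infty$. Hence $\sigma^{\deg c}a\in mP'$. As $P'$ is $\sigma$-invariant, $P\subseteq P'$. Equality follows by symmetry. ∎

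*Proof of Theorem 1.1.* Write $Q_{gr}(A)=D[t^{\pm1};\psi]$. Replace $t$ by $u^{-1}t$, with $u$ as in Proposition 5.1. This replaces $\psi$ by a monomial automorphism $\varphi$. Its linear part $\sigma$ has finite order by Lemma 5.2. This proves (1).

Let $r_0$ be the order of $\sigma$. Then $\varphi^{r_0}$ is diagonal and $A^{(r_0)}$ satisfies Assumption 3.1. By Theorem 4.2, we may apply Proposition 7.1 to $A^{(r_0)}$. After rescaling, we obtain a multiple $r$ of $r_0$ and a rational polytope $P$ with these properties:

* $N(u)\subseteq mP$ for nonzero $u\in A_m$ whenever $r\mid m$;
* $rP$ is the convex hull of the $N(u)$ for $u\in A_r$;
* there is a nonzero graded $(A^{(r)},B(rP,\varphi^r))$-bimodule in $Q^{(r)}$, finitely generated on both sides.

We check that $\sigma P=P$. Choose nonzero homogeneous $c,c'\in A$ with degrees congruent to $1$ and $-1$ modulo $r$. For $0\neq u\in A_r$, the elements $cu^kc'$ lie in $A^{(r)}$, and
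$$v_w(cu^kc')=k\,v_{w\sigma}(u)+O(1).$$
Letting $k\to\infty$ gives $\sigma N(u)\subseteq rP$. Hence $\sigma P\subseteq P$, and equality holds because $\sigma$ has finite order.

So $B=B(P,\varphi)$ is defined, and $B^{(r)}=B(rP,\varphi^r)$. Lemma 7.2(1) now gives (3). Lemmas 2.2 and 7.2(2) give (2). ∎

*Proof of Corollary 1.2.* Equivalence gives $|B_{m-k}|\le|A_m|\le|B_{m+k'}|$ for fixed $k,k'$. Since $|B_m|$ counts the lattice points of $mP$, part (1) follows.

For (2), let $K^{**}$ be the double dual of $K$ over $B$. Then $A\subseteq\operatorname{End}_B(K)\subseteq\operatorname{End}_B(K^{**})$. The last ring is an equivalent order to $B$, and hence to $A$. If $A$ is a maximal order, it therefore equals $A$. ∎

*Proof of Theorem 1.3.* Here $\widetilde T=S[z_0^{-1},z_1^{-1},z_2^{-1}]$ is an anisotropic torus of rank $3$, and $\varphi$ is diagonal. The algebra $A$ is finitely generated, has GK-dimension $3$, and has the same quotient division ring as $\widetilde T$.

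Apply Corollary 4.3 to the torus $\widetilde T$. It gives $cAc'\subseteq\widetilde T$. As in Notation 2.1, we may take $c$ and $c'$ to be homogeneous. After multiplying by powers of $t$, they lie in $D$. The theorem now follows from Proposition 7.1 and Lemmas 7.2 and 2.2. ∎

## 8. Examples

The following examples show the role of the hypotheses.

**Example 8.1.** Let $n=2$, with $q_{12}$ not a root of unity, and let $\varphi=1$. Then $T$ is anisotropic, but $\widetilde T$ is not. The formulae
$$\psi(x_1)=x_1(1+x_2),\qquad\psi(x_2)=x_2,\qquad\psi(t)=t$$
define an automorphism of $Q$. Let $P=[-1,1]^2$ and $A=\psi(B(P,1))$. This is a cg noetherian domain of GK-dimension $3$.

The algebra $A$ contains $u=(1+x_2)^{-1}x_1^{-1}t$. The function $v_w(u)=-w_1-\min(0,w_2)$ is not concave. By Lemma 2.4, $A$ is not an equivalent order to any $B(P',1)$ formed from $T$ and $t$. Similarly, Corollary 4.3 fails for $\psi(T)$.

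The same construction applies to the rank four torus $T\otimes T$, which has centre $\Bbbk$. So anisotropy cannot be replaced by triviality of the centre.

**Example 8.2.** Let $T$ be anisotropic of rank $n\geq3$, and let $R$ be generated by $T$ and $(1+x_1)^{-1}$. Then $R$ is the localisation of $T$ at the Ore set generated by the monomial conjugates of $1+x_1$. So $R$ is finitely generated and noetherian, with quotient ring $D$.

The function $w\mapsto v_w((1+x_1)^{-1})$ is not concave, so there is no inclusion $cRc'\subseteq T$. Thus the growth hypothesis in Theorem 1.5 cannot be replaced by a chain condition.
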